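\documentclass[a4paper]{amsart}
\usepackage{amssymb, amsthm, enumerate, mathtools}
\usepackage[headings]{fullpage}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
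\newcommand{\bP}{\mathbf{P}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\hL}{\widehat{\Lambda}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\htimes}{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\PGSp}{PGSp}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

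\begin{document}

\begin{abstract}
Let $f$ and $g$ be newforms of weight 2 which do not have complex multiplication and are not twists of one another. We prove that the Bloch--Kato Selmer group of $V(f) \otimes V(g)(1)$ vanishes, for every prime $p$ and over every totally real or CM field. In particular, the finiteness theorem of Lei--Loeffler--Zerbes holds with no condition on the $p$-adic $L$-function, on the prime $p$, or on the characters of the two forms.
\end{abstract}

\title[Selmer groups for Rankin--Selberg convolutions]{Vanishing of Selmer groups for Rankin--Selberg convolutions of modular forms of weight two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Outline}

In \cite{LLZ}, Lei, Loeffler and Zerbes attached an Euler system to the tensor product $V = V(f) \otimes V(g)$ of the $p$-adic Galois representations of two weight 2 newforms. Their main application (Theorem 7.4.2 of \emph{op.cit.}) is the finiteness of the strict Selmer group of $V(1)$. It requires ten hypotheses on $f$, $g$ and $p$, and also the non-vanishing of Hida's $p$-adic $L$-function at $s = 1$. Since the weights are equal, the complex $L$-function has no critical values, and this non-vanishing is an open problem. For forms of different weights, the reciprocity laws of \cite{KLZ, LZ} relate the Euler system to critical values; and when $g$ is the complex conjugate of $f$ one has the theory of adjoint Selmer groups \cite{Fla, NT, ACHTW}. For two unrelated forms of weight 2, all the results in the literature known to us assume that a $p$-adic $L$-value or a Beilinson--Flach class is non-zero.

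In this paper we remove that assumption, together with eight of the ten hypotheses. We show (Theorem \ref{thm:newforms}) that if $f$ and $g$ are not of CM type and are not twists of one another, then
\[ H^1_f\big(F', V(f) \otimes V(g)(1)\big) = 0 \]
for \emph{every} prime $p$ and every totally real or CM field $F'$. Thus $p$ may be 2, or divide the levels, or be non-ordinary for both forms; the residual representations are arbitrary; and both characters may be trivial. It follows that $H^1_f(\QQ, V^*)$ has dimension exactly 1, which proves the rank part of the Bloch--Kato conjecture for $L(f, g, s)$ at $s = 1$ and $s = 2$ (Corollary \ref{cor:BK}). These results are deduced from a theorem on abelian varieties with real multiplication over totally real fields (Theorem \ref{thm:main}).

We do not use the Euler system. Suppose that $c$ is a non-zero Selmer class. We regard it as a first-order deformation of $\sigma = V(f) \oplus V(g)$ in $\GSp_4$. In \S\ref{sect:approx} we find a modular abelian variety $A$, over a larger totally real field, whose Tate module $\rho_A$ is congruent to $(1 + p^\kappa c)\sigma$ to high precision. In \S\ref{sect:family} we join $\sigma$ to $\rho_A$ by a one-parameter family of representations, at the cost of ramification at Taylor--Wiles primes. The precision needed for this is independent of the field, and that is where we use $c \ne 0$.

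In \S\S\ref{sect:siegel}--\ref{sect:patch} we construct a coherent sheaf by patching Hilbert--Siegel modular forms of weight 2. In \S\ref{sect:lgc} we show that the Galois representations carried by its stalk at $\rho_A$ are de Rham. This implies that the whole family lies in the support of the sheaf, on a component of positive codimension. On the other hand, Arthur's multiplicity formula for Yoshida lifts forces the stalk at $\sigma$ to be free. This is the required contradiction (\S\ref{sect:main}).

\subsection*{Remark}
The argument depends on the modularity lifting theorem of Boxer, Calegari, Gee and Pilloni \cite{BCGP}. Like that paper, it uses Arthur's classification \cite{Art, GT}. Patching at a point of characteristic 0 is an idea of Pan \cite{Pan} and Newton--Thorne \cite{NT}, and the numerology of irregular weights is that of Calegari--Geraghty \cite{CG}. The use of a non-split extension as a substitute for irreducibility goes back to Skinner--Wiles \cite{SW}. The successive approximation in \S\ref{sect:family} is modelled on Fakhruddin--Khare--Patrikis \cite{FKP}, and potential modularity without residual hypotheses was recently developed for $\GL_2$ by Thorne \cite{Tho}. In \S\ref{sect:lgc} we combine Coleman's construction of families \cite{Col} with Kisin's interpolation of periods \cite{Kis03}, in the spirit of the patched eigenvarieties of \cite{BHS}.

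We obtain no bound for the order of the finite Selmer group, and we do not prove that the Beilinson--Flach class itself is non-zero.

\section{Approximation by abelian varieties}\label{sect:approx}

\subsection{The setting}

We write $\varepsilon$ for the cyclotomic character. Frobenius elements are geometric, and $\varepsilon^{-1}$ has Hodge--Tate weight $1$.

\begin{assumption}\label{ass:main}
The number fields $F$ and $L$ are totally real, $\lambda \mid p$ is a prime of $L$, and $\cO$ is the ring of integers of $E = L_\lambda$. We are given abelian varieties $B_1, B_2$ over $F$, of dimension $[L:\QQ]$, with actions of $\cO_L$. If $\rho_i$ is the dual of $T_\lambda B_i$, then the Zariski closure over $E$ of the image of $\rho_1 \times \rho_2$ contains $\SL_2 \times \SL_2$.
\end{assumption}

Choose $\cO_L$-linear polarizations of the $B_i$, scaled so that the $\lambda$-adic Weil pairing of $B_1 \times B_2$ is a multiple of a perfect pairing. Then $\sigma = \rho_1 \oplus \rho_2$ takes values in $\GSp_4(\cO)$, with multiplier $\varepsilon^{-1}$. Let $M_4 = M^+ \oplus M^-$ be the decomposition into block diagonal and block antidiagonal matrices. It induces $\mathfrak{sp}_4(\cO) = \fh \oplus W$, where $\fh = \mathfrak{sl}_2 \oplus \mathfrak{sl}_2$ and $W \cong \Hom(\rho_2, \rho_1)$. After inverting $p$, these three summands are absolutely irreducible and pairwise non-isomorphic.

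Our aim is to show that $H^1_f(F, W \otimes E) = 0$. As restriction is injective, we may enlarge $F$ and suppose that $[F:\QQ] \ge 3$ and that the $B_i$ are semistable. Let $S$ be the set of places dividing $p$ or the conductor of $B_1 \times B_2$; we use the same letter for the places above these in any extension.

\emph{From now until \S\ref{sect:main} we suppose that $c: G_{F,S} \to W$ is a cocycle representing a non-zero element of $H^1_f(F, W \otimes E)$.} After doubling $c$, it is a coboundary at each real place.

Let $\fB_0 = M^+(\cO) \oplus \eta M^-(\cO)$, with $\eta^2 = 0$. Then
\[ \rho_0 = (1 + \eta c)\sigma : G_F \to \fB_0^\times \]
is a homomorphism. Its image $\Pi$ acts by conjugation on $\fg = \fh \oplus \eta W$.

\begin{definition}
A finite extension $F'/F$ is \emph{admissible} if it is totally real and $\rho_0(G_{F'}) = \Pi$.
\end{definition}

The Frattini subgroup of $\Pi$ is open, so any totally real extension linearly disjoint from its fixed field is admissible.

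\subsection{A uniform constant}

Fix $\gamma \in \Pi$ of multiplier 1 whose image in $M^+(\cO)$ has a characteristic polynomial of non-zero discriminant $\fd$. Put $X_j = \gamma^j - \gamma^{-j} \in \fg$ for $j = 1, 2$.

\begin{lemma}\label{lem:TW}
There is an integer $C$, depending only on $\Pi$ and $\gamma$, with the following property. Let $F'$ be admissible, $\Sigma \supseteq S$ finite, and $m \ge 1$. Then there are $g_1, \dots, g_r \in G_{F',\Sigma}$, with $\rho_0(g_i) = \gamma$, such that $p^C$ kills every $\zeta \in H^1(G_{F',\Sigma}, \fg^\vee(1)/p^m)$ satisfying $\langle \zeta(g_i), X_j \rangle = 0$ for all $i, j$.
\end{lemma}

\begin{proof}
The class of the extension $0 \to W \to \fg \to \fh \to 0$ is the image of $c$ under the map $W \to \Hom(\fh, W)$ given by the bracket. This map is a split injection after inverting $p$, so the extension does not split over $E$. The $X_j$ project to a basis of a Cartan subalgebra of $\fh \otimes E$. Hence the $E[\Pi]$-module they generate surjects onto $\fh \otimes E$; it must then meet $W \otimes E$, so it is all of $\fg \otimes E$. Thus the $\cO[\Pi]$-span of the $X_j$ contains $p^{C_1} \fg$ for some $C_1$.

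By \cite{Bog}, there is $z \in \Pi$ whose image in $M^+$ is a scalar $a$ of infinite order. It centralizes $\Pi_1 = \Pi \cap (1 + \eta W)$, it is central modulo $\Pi_1$, and it acts by $a^{-2}$ on each of the two graded pieces $D$ of $\fg^\vee(1)/p^m$. So $a^2 - 1$ kills $H^1(\Pi/\Pi_1, D)$ and $\Hom_\Pi(\Pi_1, D)$. Therefore $(a^2-1)^4$ kills $H^1(\Pi, \fg^\vee(1)/p^m)$.

The cohomology group in the statement is finite. We can thus choose the $g_i$ so that the conditions on $\zeta$ imply $\langle \zeta(g), X_j\rangle = 0$ for every lift $g$ of $\gamma$. Comparing two lifts, we see that the $\Pi$-stable set $\zeta(\ker \rho_0)$ is orthogonal to the $X_j$. Hence $p^{C_1}\zeta$ is inflated from $\Pi$, and the result follows.
\end{proof}

We fix such a $C \ge 2$ with $\fd \mid p^C$, and we set $n = 10C$.

\subsection{The auxiliary abelian variety}

Let $R = \cO[[t]]$. For an integer $\kappa \ge n + 3$, to be chosen below, put
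\[ y = p^{\kappa - 1} t, \qquad \fB = M^+(R) \oplus y M^-(R) \subset M_4(R), \]
so that $\fB / t\fB = \fB_0$. Let $\cG$ be the profinite group of elements of $\fB^\times \cap \GSp_4(R)$ with multiplier in $\ZZ_p^\times$. We also write $\rho_0$ for the $\fB$-valued function $(1 + yc)\sigma$; it is multiplicative modulo $p^n t \fB$.

\begin{proposition}\label{prop:A}
For a suitable $\kappa$, there exist an admissible extension $F'/F$ and a semistable abelian variety $A/F'$ of dimension $2[L:\QQ]$, with an action of $\cO_L$ and good reduction outside $S$, such that the dual $\rho_A: G_{F'} \to \GSp_4(\cO)$ of $T_\lambda A$ has the following properties.
\begin{enumerate}[(i)]
\item It is absolutely irreducible over $E$, and $\rho_A \equiv (1 + p^\kappa c)\sigma \bmod p^{\kappa + n + 2}$.
\item It is attached to a cuspidal automorphic representation $\pi$ of $\PGSp_4 / F'$, of parallel weight 2 and of general type, whose local parameters are those of $A$ at all finite places.
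\item For each decomposition group $G_v$ at a place $v \in S$ of $F'$, there is a continuous homomorphism $\rho_v : G_v \to \cG$ of multiplier $\varepsilon^{-1}$, congruent to $\rho_0$ modulo $p^n t \fB$, and equal to $\rho_A$ at $t = p$. If $v \mid p$, its reduction modulo any power of $t - p$ is semistable.
\end{enumerate}
\end{proposition}

We shall use two known theorems.

\begin{theorem}[{Moret-Bailly; \cite[Proposition 3.1.1]{BLGGT}}]\label{thm:MB}
Let $X$ be a smooth geometrically connected variety over a number field $F$. For finitely many places $v$, let $F'_v/F_v$ be finite Galois and let $\Theta_v \subseteq X(F'_v)$ be a non-empty Galois-stable open set. Then there is a finite Galois extension $F'/F$ with completions $F'_v$, linearly disjoint from any prescribed finite extension, and a point of $X(F')$ lying in $\Theta_v$ at every place above each $v$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 8.4.1]{BCGP}}]\label{thm:BCGP}
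Let $q \ge 3$ split completely in the totally real field $F$. Let $\varrho: G_F \to \GSp_4(\overline{\QQ}_q)$ have multiplier $\varepsilon^{-1}$, be unramified almost everywhere and pure at all finite places, and be ordinary of weight 2 at each $v \mid q$ with residually distinct unit roots. Suppose that $\overline\varrho$ is vast and tidy, and arises from an ordinary cuspidal representation of parallel weight 2 whose Galois representation has multiplier $\varepsilon^{-1}$ and is everywhere pure. Then $\varrho$ arises from such a representation, compatibly with the local Langlands correspondence at all finite places.
\end{theorem}

For large $q$, the condition ``vast and tidy'' holds if the image is $\GSp_4(\FF_q)$. It also holds if $\overline\varrho$ is induced from a quadratic extension, unramified at $q$, over which its image contains $\SL_2(\FF_q)^2$ \cite[\S 7.5]{BCGP}.

\begin{proof}[Proof of Proposition \ref{prop:A}]
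\emph{Step 1: local coordinates.} By Theorem \ref{thm:MB} for the affine line, we may make an admissible extension and suppose that $\rho_0 \bmod p^{n+2}$ is trivial on every decomposition group above $S$.

For $v \in S$, consider the rigid space of lifts of $\overline\sigma|_{G_v}$ to $\GSp_4$ with multiplier $\varepsilon^{-1}$, required to be semistable of the same Hodge type as $\sigma$ if $v \mid p$. Since $\sigma|_{G_v}$ is pure, this space is smooth at $\sigma$ \cite[\S 3]{BG}. Its tangent space contains the cocycle $c|_{G_v}$, because the class of $c$ lies in $H^1_f$. Let $Z_v$ be the lattice of integral cocycles in the tangent space; then $c|_{G_v} \in p^{n+2} Z_v$. For some $e$, a neighbourhood of $\sigma$ is parametrized by $u \in p^e Z_v$ as
\[ \sigma_u = \Big(1 + u + \sum_{j \ge 2} P_j(u)\Big)\sigma, \]
where $P_j$ is homogeneous of degree $j$ and its coefficients take values in $p^{-ej} M_4(\cO)$. We choose $\kappa \ge n + 3 + 2e$ so large that, for all $v \in S$, each $\cO$-point congruent to $\sigma$ modulo $p^{\kappa+n+2}$ is $\sigma_u$ for some $u \in p^{\kappa+n+2} Z_v$. The same constants serve for all conjugates of $G_v$.

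\emph{Step 2: a moduli space.} The function $(1 + p^\kappa c)\sigma$ is a homomorphism modulo $p^{\kappa+n+2}$. Let $X/F$ parametrize polarized abelian varieties with $\cO_L$-action, in the geometric component of $B_1 \times B_2$, together with a symplectic isomorphism between this homomorphism and the reduction of the dual $\lambda$-adic Tate module. The variety $X$ is smooth, and it is geometrically connected by strong approximation. The boundary of its minimal compactification has codimension at least 2. For $v \in S$ or $v \mid \infty$, the variety $B_1 \times B_2$ defines a point of $X(F_v)$. We take $\Theta_v$ to be a neighbourhood of it; for finite $v$ we can ensure, by local constancy \cite{Kis99}, that its points have semistable reduction.

\emph{Step 3: two auxiliary primes.} Choose a real quadratic field $K_0 \not\subseteq F$ and a non-CM elliptic curve $E_0/K_0$, with surjective mod 3 representation, which is not geometrically isogenous to its conjugate. Let $A_0 = \operatorname{Res}_{K_0/\QQ} E_0$. All symplectic $L$-vector spaces of dimension 4 are isomorphic, so some point $x \in X(\overline{\QQ})$ admits a polarized $L$-linear quasi-isogeny to $A_0 \otimes \cO_L$.

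Choose two large primes $q, q'$ which split completely in a Galois number field containing $F$, $L$ and $K_0$, over which $x$ and the quasi-isogeny are defined. By Serre's open image theorem we may assume that, at each of them, the two traces of Frobenius of $E_0$ are non-zero and distinct. Then $A_0$ is ordinary at $q$ and $q'$, with residually distinct unit roots. Fix $\fq \mid q$ in $L$. For $v \mid qq'$ let $\Theta_v$ be a neighbourhood of $x$ in $X(F_v)$ on which the reduction and the $\fq$-torsion are constant. By the Chebotarev theorem for $X$, we may impose finitely many further conditions $\Theta_v \subseteq X(F_v)$, consisting of points of good reduction, which force the Galois image on the $\fq$-torsion to meet every conjugacy class of $\GSp_4(\FF_q)$, and thus to be the whole group.

\emph{Step 4: good reduction.} By Bertini's theorem, there is a smooth, geometrically connected, \emph{complete} curve $X_1 \subset X$ passing through a CM point and through an algebraic point of each $\Theta_v$. The universal abelian scheme extends over a proper model of $X_1$ away from finitely many places, so outside these every point of $X_1$ has good reduction. At each of these places where no condition has been imposed, choose $F'_v$ over which the CM point is defined and has good reduction, and let $\Theta_v$ be the set of points of good reduction in $X_1(F'_v)$.

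Theorem \ref{thm:MB} applied to $X_1$ now gives $A$, over an admissible extension $F_1$, satisfying the congruence in (i). It has surjective Galois image on $A[\fq]$, so $\rho_A$ is absolutely irreducible by Faltings' theorem.

\emph{Step 5: modularity.} Apply Theorem \ref{thm:MB} over $F_1$ to the moduli space of principally polarized abelian surfaces $A'$ with symplectic isomorphisms $A'[q] \cong A[\fq]$ and $A'[q'] \cong A_0[q']$. It has real points, and $A_0$ gives a local point at each place above $qq'$. We obtain $A'$, close to $A_0$ at these places, over an admissible extension $F'$ in which $q$ and $q'$ split completely. In both steps we choose the extensions so as to preserve the images of all the residual representations mentioned.

The curve $E_0$ is modular over $F'K_0$, since its mod 3 representation is surjective \cite[Theorem 3]{FLS}. So $A_0$ is modular over $F'$, by automorphic induction and descent to $\GSp_4$. Theorem \ref{thm:BCGP} at $q'$ shows that $A'$ is modular, and the same theorem at $q$ shows that $A$ is modular. Its automorphic representation is of general type, since its Galois representation is irreducible \cite[\S 2.9]{BCGP}. This proves (ii).

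\emph{Step 6: local families.} The places in $S$ split completely in $F_1$, so $\rho_A|_{G_v} = \sigma_{u_A}$ with $u_A \in p^{\kappa+n+2} Z_v$. Put $\rho_v = \sigma_{u(t)}$, where
\[ u(t) = y\,(1 - t/p)\, c|_{G_v} + (t/p)^2 u_A. \]
Both $u(t) - yc$ and $\sum_{j \ge 2} P_j(u(t))$ take values in $p^n t y M_4(R) \subseteq p^n t \fB$, and $u(p) = u_A$. Restricting to $F'$ gives (iii).
\end{proof}

We now replace $F$ by $F'$ and put $d = [F:\QQ]$. From here on we are free to enlarge $E$, and we suppose in particular that it contains the eigenvalues of $\gamma$.

\section{A family of Galois representations}\label{sect:family}

\subsection{Taylor--Wiles primes}

Let $\Sigma$ consist of $S$ and the places above one further odd prime (which will be used to make the level neat). Put $m_0 = 3C + 1$, and let $g_1, \dots, g_r \in G_{F, \Sigma}$ be given by Lemma \ref{lem:TW} for $m = m_0$. For each $N \ge 1$, choose a set $Q_N = \{v_{1,N}, \dots, v_{r,N}\}$ of places outside $\Sigma$, of norm $1 \bmod p^{N}$, with Frobenius elements converging to $g_1, \dots, g_r$ as $N \to \infty$.

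We fix a non-principal ultrafilter on the integers $N$; ``almost all $N$'' and ``ultraproduct'' refer to it.

\begin{definition}
Let $\Gamma$ be the profinite completion of $\prod_N G_{F, \Sigma \cup Q_N}$ with respect to those homomorphisms to finite groups which are ultraproducts of continuous homomorphisms.
\end{definition}

There is a natural surjection $\Gamma \to G_{F, \Sigma}$. Each decomposition group $G_v$ maps diagonally to $\Gamma$, and this map is continuous because $G_v$ is topologically finitely generated. The chosen Frobenius elements at $v_{i,N}$, and generators of tame inertia there, define elements of $\Gamma$, which we denote by $g_i$ and $\tau_i$.

\subsection{Construction of the family}

\begin{proposition}\label{prop:family}
There is a continuous homomorphism $\rho: \Gamma \to \cG$ of multiplier $\varepsilon^{-1}$ which is congruent to $\rho_0$ modulo $p^{7C} t \fB$, is equal to $\rho_A$ at $t = p$, and is conjugate to $\rho_v$ on $G_v$ for each $v \in S$.
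\end{proposition}

\begin{proof}
Let $J = t(t-p)$ and $\fg_R = \fB \cap \mathfrak{sp}_4(R)$. For $a \ge 2$, the subgroup $\cG_a = \exp(p^a J \fg_R)$ consists of the elements of multiplier 1 which are congruent to 1 modulo $p^a J \fB$. For $a \ge 7C$, the logarithm identifies $\cG_a / \cG_{a + m_0}$ with $D = (\fg/p^{m_0})[[t]]$, a product of copies of $\fg/p^{m_0}$. The map $\cG_{a+C}/\cG_{a+C+m_0} \to \cG_a/\cG_{a+m_0}$ then becomes multiplication by $p^C$.

By Proposition \ref{prop:A}(i) we can write $\rho_A = \exp(\xi)\exp(p^\kappa c)\sigma$, where $\xi$ is a function with values in $p^{\kappa+n+2}\mathfrak{sp}_4(\cO)$. Put
\[ \varrho_1 = \exp\big((t/p)^2 \xi\big) \exp(yc)\, \sigma : G_{F,S} \to \cG. \]
This is congruent to $\rho_0$ modulo $p^n t\fB$ and to $\rho_A$ modulo $(t-p)\fB$. Since $\fB$ is free over $R$, it follows that $\varrho_1$ is a homomorphism modulo $\cG_n$, and that it agrees with $\rho_v$ modulo $\cG_n$ for $v \in S$.

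Fix a large $N$, and write $Q = Q_N$ and $G = G_{F, S \cup Q}$. By Lemma \ref{lem:TW}, the classes in $H^1(G, \fg^\vee(1)/p^{m_0})$ which vanish at all places of $Q$ are killed by $p^C$. By Poitou--Tate duality, $p^C$ therefore kills
\begin{equation}\label{eq:PT}
\ker\Big(H^2(G, D) \to \prod_{v \in S \cup Q \cup \infty} H^2(G_v, D)\Big) \quad\text{and}\quad \operatorname{coker}\Big(H^1(G, D) \to \prod_{v \in S} H^1(G_v, D)\Big).
\end{equation}

Call $\varrho: G \to \cG/\cG_a$ a \emph{solution of precision $a$} if it is a continuous homomorphism of multiplier $\varepsilon^{-1}$, congruent to $\varrho_1$ modulo $\cG_{7C}$, and $\cG_{7C}$-conjugate to $\rho_v$ on $G_v$ for $v \in S$. We have a solution of precision $n$. Given one of precision $a$, with $n \le a < N - m_0$, we construct one of precision $a + 1$.

We claim first that $\varrho \bmod \cG_{a-C}$ lifts to $\cG/\cG_N$ on each decomposition group. For $v \in S$ this is clear. At a real place, lift the image of complex conjugation to $g \in \cG$, and replace $g$ by the involution $g \exp(-\frac12 \log g^2)$.

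At $v \in Q$, lift the images of Frobenius and of a generator of tame inertia to $g$ and $\exp(Y)$. Then $(\Ad g - 1) Y \in p^a J \fg_R$. The characteristic polynomial of $\Ad g$ is $(X-1)^2\psi(X)$, and $(X-1)\psi(X)$ kills $\Ad g$. Moreover $\psi(1)$ divides $p^C$, since $g \equiv \gamma \bmod p^{7C}$. So $Y' = \psi(\Ad g) Y/\psi(1)$ commutes with $g$ and is congruent to $Y$ modulo $p^{a-C} J \fg_R$. The pair $(g, \exp Y')$ gives the required lifting, which proves the claim.

The obstruction to lifting $\varrho \bmod \cG_{a-C}$ by $m_0$ steps thus lies in the first group in \eqref{eq:PT}. Hence $\varrho \bmod \cG_{a-2C}$ lifts to a homomorphism $\varrho'$ modulo $\cG_{a-2C+m_0}$. On each $G_v$ with $v \in S$, it differs from a conjugate of $\rho_v$ by a class in $H^1(G_v, D)$. The images of these classes with coefficients in $\cG_{a-3C}/\cG_{a-3C+m_0}$ come from a global class, by \eqref{eq:PT}. Modifying $\varrho'$ by this class gives a solution of precision $a - 3C + m_0 = a + 1$.

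So we have solutions of precision $N - m_0$ for all large $N$. Since $\cG$ is profinite, their limit along the ultrafilter is the required $\rho$.
\end{proof}

\subsection{The tangent space at $\rho_A$}

Let $R_A$ be the complete local $E$-algebra classifying continuous deformations of $\rho_A: \Gamma \to \GSp_4(E)$, with multiplier $\varepsilon^{-1}$, which are de Rham at the places above $p$.

\begin{proposition}\label{prop:tangent}
The tangent space of $R_A$ has dimension at most $2r - d$.
\end{proposition}

\begin{proof}
Write $\ad$ for $\mathfrak{sp}_4(E)$ with the action given by $\rho_A$. By purity we have $H^1 = H^1_f$ at each finite $v \nmid p$, and $H^1_g = H^1_f$ at each $v \mid p$. So the map $\xi \mapsto (\xi(\tau_i))_i$ sends the tangent space into the $2r$-dimensional space $\bigoplus_i \ad^{g_i}$, with kernel contained in $H^1_f(F, \ad)$. By the reciprocity law, applied modulo each power of $p$ for almost all $N$, its image is orthogonal to the image of
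\begin{equation}\label{eq:loc}
H^1_f(F, \ad^\vee(1)) \to \bigoplus_i (\ad^{g_i})^\vee, \qquad \zeta \mapsto (\zeta(g_i))_i
\end{equation}
(once the pairing on each summand is scaled by a suitable unit).

The map \eqref{eq:loc} is injective. Indeed, $\fg_A = \fg_R/(t-p)$ is a stable lattice in $\ad$, congruent to $\fg$ modulo $p^{m_0}$, and the elements $\rho_A(g_i)^{j} - \rho_A(g_i)^{-j}$ reduce to $X_j$. So if $\zeta \in H^1(G_{F,\Sigma}, \fg_A^\vee(1))$ maps to zero, Lemma \ref{lem:TW} shows that $p^C \zeta$ is divisible by $p^{m_0}$. This is impossible if $\zeta$ is primitive modulo torsion.

The dimension is therefore at most $2r + \dim H^1_f(F, \ad) - \dim H^1_f(F, \ad^\vee(1))$. By the global Euler characteristic formula this equals $2r + 3d - 4d$, where $3d$ comes from the places above $p$ and $4d$ from the real places.
\end{proof}

\section{Hilbert--Siegel modular forms}\label{sect:siegel}

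\subsection{Shimura varieties}

Packets of general type are stable, so we may take $\pi$ to be generic at all finite places and holomorphic at infinity. Let $K_v \subset \PGSp_4(F_v)$ be the paramodular group whose level is the conductor of $\pi_v$. Then $\dim \pi_v^{K_v} = 1$ \cite[Theorem 7.5.4]{RS}.

The Shimura variety of level $K = \prod K_v$ is the quotient, by a finite group $\Xi$, of a finite union $Y$ of fine moduli spaces of polarized abelian varieties with $\cO_F$-action (cf.~\cite[\S 3.3]{BCGP}). The group $\Xi$ accounts for the centre, for totally positive units modulo squares, and for a neat level at $\Sigma - S$. It does not change when we add the level structures at $Q_N$ used below. \emph{All cohomology groups are understood to be $\Xi$-invariants}; taking these is exact after inverting $p$.

Let $Y_I$ be the analogous variety with Iwahori level $I_v$ at each $v \mid p$. We write $\cY$ and $\cY_I$ for the normal flat models over $\cO$ constructed in \cite{Lan1}, and $\omega$ for the determinant of the Hodge bundle. Hecke correspondences outside $\Sigma$ are finite \'etale over these models. Their minimal compactifications $\cY^*$, $\cY_I^*$ are normal and projective, with boundary of codimension $2d \ge 6$. On $\cY_I^*$ the bundle $\omega$ extends to an ample line bundle.

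In weight $k$, let $\chi_w(X)$ be the Hecke polynomial at $w$, normalized so that its roots are $q_w^{k - 3/2}$ times the Satake parameters. At Iwahori level we define $\chi_v$ in the same way, using the centre of the Hecke algebra. The operator $U_v = q_v^{k-3}[I_v \diag(\varpi_v, \varpi_v, 1, 1) I_v]$ is a root of $\chi_v$.

\subsection{Multiplicities in weight 2}

For $\varrho = \sigma$ or $\rho_A$, let $h^i(\varrho)$ be the dimension of the generalized eigenspace of $H^i(Y, \omega^2)$ on which the Hecke operators outside $\Sigma$ have the eigenvalues determined by $\varrho$.

\begin{proposition}\label{prop:mult}
We have $h^0(\rho_A) = 1$ and $h^1(\rho_A) = d$. At least one of $h^0(\sigma)$ and $h^1(\sigma)$ is zero.
\end{proposition}

\begin{proof}
For $i \le 1$, the higher Koecher principle \cite{Lan2} identifies $H^i(Y, \omega^2)$ with the cohomology of a toroidal compactification. This is the relative Lie algebra cohomology of the space of automorphic forms \cite{Su}, which decomposes according to cuspidal support.

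Let $\Pi'$ be the isobaric transfer to $\GL_4$ of a representation that contributes. For $\rho_A$ it is cuspidal, by strong multiplicity one. For $\sigma$, we claim that the cuspidal support is $\PGSp_4$ itself and that the parameter is of Yoshida type.

The $B_i$ become modular over a common totally real Galois extension \cite[Theorem 5.4.1]{BLGGT}. Brauer induction and Rankin--Selberg theory then show that the partial $L$-functions of $\sigma \otimes \sigma^\vee$ and of $(\wedge^2 \sigma)(1) = 1 \oplus 1 \oplus W$ both have poles of order exactly 2 at $s = 1$. The Satake parameters have absolute value 1, so the constituents of $\Pi'$ are unitary. By the first pole there are exactly two of them, and they are not isomorphic. The only remaining possibility coming from a proper Levi subgroup is $\Pi' = \pi' \boxplus \pi'^\vee$, where $\pi'$ is a representation of $\GL_2$ with non-trivial central character. In that case the exterior square $L$-function would have a simple pole. This proves the claim.

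In both cases the packet at each real place has two members. The holomorphic limit of discrete series contributes one dimension in degree 0, and the generic one contributes one dimension in degree 1 \cite[\S 3.10]{BCGP}. At a finite place, only the generic member of the packet has paramodular vectors \cite[Theorem 1.1]{Schm}. Now apply Arthur's multiplicity formula \cite{Art, GT}. For $\rho_A$, each choice at infinity occurs once, so $h^i(\rho_A) = \binom{d}{i}$ for $i \le 1$. For $\sigma$, the number of non-generic components must be even, so $h^i(\sigma) = 0$ unless $i \equiv d \bmod 2$.
\end{proof}

\subsection{Level structures at $Q_N$}\label{sect:largeweight}

Let $\cY_0(N) \to \cY$ be the cover with Iwahori level at $Q_N$. Let $\Delta_N$ be the maximal $p$-power quotient of the product of the finite tori of $\PGSp_4$ at these places, and $\cY_1(N) \to \cY_0(N)$ the corresponding $\Delta_N$-torsor. We define $\cY_{I,1}(N)$ similarly.

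The weights $\mu_1^{\pm 1}, \mu_2^{\pm 1}$ of the standard representation of $\Sp_4$ are cocharacters of $\PGSp_4$. Evaluating $\mu_j$ on the elements which correspond to $g_i$ and $\tau_i$ under local class field theory gives commuting invertible Hecke operators $a_{ij}$ and $\delta_{ij}$ on $\cY_1(N)$. We use the unitary normalization for these, with the square root of $q_v$ which is close to 1. The $\delta_{ij}$ make $\cO[\Delta_N]$ a quotient of $\Lambda = \cO[[\ZZ_p^{2r}]]$.

We recall the following facts about forms of large even weight $k$ on $Y_{I,1}(N)$. The Hecke operators outside $\Sigma \cup Q_N$, and the centres of the Hecke algebras at $Q_N$ and at $p$, act semisimply. Each system of eigenvalues has a semisimple four-dimensional Galois representation $\varrho \cong \varrho^\vee \otimes \varepsilon^{3-2k}$, with Frobenius polynomials $\chi_w$. At $v \mid p$ it is semistable, with Hodge--Tate weights $0, k-2, k-1, 2k-3$, and $\chi_v$ is the characteristic polynomial of the linearized Frobenius $\varphi_v$ on $\DD_{\st}(\varrho)$. At $v = v_{i,N}$ we have, for all integers $a, b$,
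\begin{equation}\label{eq:atQ}
\tr \varrho(g_i^a \tau_i^b) = q_v^{a(k-3/2)} \sum_{j = 1, 2} \big(a_{ij}^a \delta_{ij}^b + a_{ij}^{-a}\delta_{ij}^{-b}\big).
\end{equation}
See \cite[\S 2.7]{BCGP} for forms of general type. For the other cusp forms, and for Eisenstein series, $\varrho$ is a sum of characters and of representations attached to Hilbert modular forms \cite[\S 2.9]{BCGP}, and the statements follow from those for $\GL_1$ and $\GL_2$.

\section{The patched module}\label{sect:patch}

\subsection{Cohomology with coefficients}

Choose a finite set $\Sigma'$ of places outside $\Sigma$ which distinguishes the eigenvalues of $\sigma$, and those of $\rho_A$, from all other systems occurring in $H^0(Y, \omega^2) \oplus H^1(Y, \omega^2)$. We include in $\Sigma'$ a place $w_0$ which splits completely in the narrow ray class field whose conductor is the level of $Y_I$, and at which the Frobenius eigenvalues of $\rho_A$ are distinct. Such a place exists because the $\fq$-adic image of $A$ is open. Define
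\[ P = \cO\big[a_{ij}^{\pm 1}, \delta_{ij}^{\pm 1}\big]\big[\text{coefficients of } X^3, X^2 \text{ in } \chi_w : w \in \Sigma'\big], \]
a ring on independent variables. The product $\Omega$ of $r$ copies of the Weyl group acts on $P$. Let $\fD_i \in P^\Omega$ be the discriminant of the polynomial with roots $a_{i1}^{\pm 1}, a_{i2}^{\pm 1}$, and put $\fD = \prod \fD_i$.

The family $\rho$ defines a homomorphism $P \to R$. It sends $a_{ij}$ and $\delta_{ij}$ to simultaneous eigenvalues of $\rho(g_i)$ and $\rho(\tau_i)$, and $\chi_w$ to the characteristic polynomial of Frobenius. Let $x_0$ and $x_A$ be its specializations at $t = 0$ and $t = p$. By Hensel's lemma the eigenvalues do lie in $R$, and
\begin{equation}\label{eq:close}
P \to R \text{ is congruent to } x_0 \text{ modulo } p^{6C} t R.
\end{equation}
In the same way we obtain a homomorphism $P \to R_A$ lifting $x_A$.

A finite $\Lambda$-module $Z$ defines an \'etale local system on $\cY_0(N)$ for large $N$. Let $\cH^i(Z)$ be the ultraproduct of the groups $H^i(\cY_0(N), \omega^2 \otimes Z)$. Let $\hL$ be the completion of $\Lambda[1/p]$ at the augmentation ideal, a power series ring over $E$ in $2r$ variables. If $Z$ is a $\hL$-module of finite length, with a stable lattice $Z^\circ$, we put
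\[ \cH^i(Z) = E \otimes_{\cO} \varprojlim_m \cH^i(Z^\circ/p^m). \]
The functor $\varprojlim^1$ vanishes on countable systems of ultraproducts. So the $\cH^i$ form a cohomological functor of $Z$, with values in $P$-modules.

Let $\cF$ be the submodule of the ultraproduct of the $H^0(\cY_1(N), \omega^2 \otimes E/\cO)$ consisting of the elements killed by an open ideal of $\Lambda$. Its Pontryagin dual $M$ is a profinite $\Lambda$-module with an action of $P$, and $\cH^0(Z) = \Hom_{\Lambda, \mathrm{cts}}(M, Z)$.

\begin{lemma}\label{lem:morita}
The action of $P$ on $\cF$ and on $\cH^i(E)$ extends to $P \rtimes \Omega$. For $i \le 1$ we have $\cH^i(E)^\Omega = H^i(Y, \omega^2)$, and
\[ \cH^i(E)[1/\fD] = P[1/\fD] \otimes_{P^\Omega} H^i(Y, \omega^2). \]
\end{lemma}

\begin{proof}
The Hecke algebra at $v \in Q_N$ is defined by the braid relations and by quadratic relations $[s]^2 = q_v [s^2] + [s] \sum_{u \in k_v^\times} [\alpha^\vee(u)]$. As $N \to \infty$, we have $q_v \to 1$, while $[s^2] \to 1$ and the sum tends to $0$ in $\Lambda$. In the limit we thus obtain the group algebra of the normalizer of the torus. This gives the first statement.

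Pullback and trace for $\cY_0(N) \to \cY$ have composites $|\Omega|$ and $\sum_{w \in \Omega} w$ in the limit. So $\cH^i(E)^\Omega$ is computed by ultrapowers of $H^i(\cY, \omega^2/p^m)$, and it equals $H^i(Y, \omega^2)$ by Lemma \ref{lem:finite}. The last formula is Galois descent, since $\Omega$ acts freely on $\operatorname{Spec} P[1/\fD]$.
\end{proof}

\subsection{A coherent sheaf}

The module $M$ need not be finitely generated, but it becomes so near $x_0$. Let $\cA$ be the power series ring over $\cO$ with one variable $z_\xi$ for each generator $\xi$ of $P$. We make it a $P$-algebra by $\xi \mapsto \xi(x_0) + p^{C+2} z_\xi$. By \eqref{eq:close}, the map $P \to R$ extends to $\cA$. Put
\[ \cM = (M \htimes_P \cA)[1/p]. \]

\begin{proposition}\label{prop:coherent}
The module $\cM$ is finitely generated over $\cA[1/p]$.
\end{proposition}

\begin{proof}
Let $\fp$ be the kernel of $x_0$ on $P^\Omega$, and let $\Phi \in \cF^\Omega[\fp]$. For each $i$ and each $0 \le a \le 3$, the ideal $\fp$ contains $\fD_i - \fd$ and $\sum_{j, \pm} a_{ij}^{\pm a}(\delta_{ij}^{\pm 1} - 1)$. By Vandermonde's formula, $\fd(\delta_{ij} - 1) \in \fp P$ for all $i, j$. So $\fd \Phi$ has Iwahori level at $Q_N$.

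For each simple reflection $s$ we have $2\fd\Phi = (1 + [s])\fd\Phi$, which is invariant under the corresponding parahoric subgroup. These subgroups generate $\prod_{v \in Q_N} K_v$. Hence $2\fd\Phi$ lies in $H^0(\cY, \omega^2 \otimes E/\cO)$, which is cofinitely generated by Lemma \ref{lem:finite}. Dually, $p^{C+1}(M_\Omega/\fp)$ is finitely generated over $\cO$. Note that this exponent does not depend on $r$.

Put $M' = M_\Omega \htimes_{P^\Omega} \cA$. The ideal $\fp$ maps into $p^{C+2}\cA$, so $p^{C+1}M'/p^{C+2}M'$ is finitely generated over $\cA$. By Nakayama's lemma for compact modules, so is $p^{C+1}M'$.

Finally, as $P[1/\fD]$ is Galois over its invariants, the map $P \otimes_{P^\Omega} M_\Omega \to M$ given by $\sum_{w \in \Omega} w$ has cokernel killed by a power of $\fD$. Since $P$ is finite over $P^\Omega$, and $\fD$ is a unit in $\cA[1/p]$, the result follows.
\end{proof}

\begin{proposition}\label{prop:stalks}
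The completed stalk $\widehat{\cM}_{x_0}$ is a free $\hL$-module of finite rank, possibly zero. The completed stalk $\widehat{\cM}_{x_A}$ is isomorphic to a non-zero quotient $\widehat{T}$ of $\hL$ by an ideal with at most $d$ generators.
\end{proposition}

\begin{proof}
Let $x$ be either point, and $\varrho$ the corresponding representation. By Lemma \ref{lem:morita} and the choice of $\Sigma'$, the localization $\cH^i(E)_x$ has dimension $h^i(\varrho)$ for $i \le 1$. By d\'evissage, $\cH^0(Z)_x$ is finite-dimensional for all $Z$. It can therefore be identified with the submodule of $\cH^0(Z)$ killed by a power of the ideal of $x$, which gives
\[ \cH^0(Z)_x = \Hom_{\hL, \mathrm{cts}}(\widehat{\cM}_x, Z). \]
Taking $Z = E$, we see that $\widehat{\cM}_x$ is minimally generated over $\hL$ by $h^0(\varrho)$ elements. The injective hull of $E$ is a union of modules of finite length, so the connecting map gives an injection
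\[ \operatorname{Ext}^1_{\hL}(\widehat{\cM}_x, E) \hookrightarrow \cH^1(E)_x. \]
Thus there are at most $h^1(\varrho)$ relations. Now apply Proposition \ref{prop:mult}.
\end{proof}

\section{Local properties at $p$}\label{sect:lgc}

Since $\widehat{\cM}_{x_A}$ is cyclic, $P$ acts on it through a homomorphism $P \to \widehat{T}$. Our goal in this section is the following theorem.

\begin{theorem}\label{thm:lgc}
The homomorphism $P \to \widehat{T}$ factors through an isomorphism $R_A \cong \widehat{T}$, and these rings have dimension $2r - d$.
\end{theorem}

Fix a non-zero Artinian quotient $T$ of $\widehat{T}$. The quotient map is an element $\Phi_T \in \cH^0(T)$, lifting a stabilization of the newform in $\pi$. By a \emph{Hecke sequence} we mean a sequence, indexed by $N$, of integral Hecke operators at places outside $\Sigma \cup Q_N$. Hecke sequences act $\hL$-linearly on $\widehat{\cM}_{x_A}$, so they act on $\Phi_T$ by elements of $T$. We shall place $\Phi_T$ in a family whose members of large weight lift to characteristic 0.

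\subsection{Overconvergent forms with coefficients}

The definition of $\cH^0(Z)$ makes sense with $\omega^k$ in place of $\omega^2$. It also makes sense with $\cY$ replaced by a flat formal model of any quasi-compact open subset $\cU$ of the good reduction locus, at any level above $p$. An admissible blow-up changes the sheaves $\cO/p^m$ only by sheaves killed by a fixed power of $p$, and the same power works on all finite \'etale covers. So the resulting Banach space $\cV^k(\cU, Z)$ is independent of the model, and correspondences at $p$ act on these spaces by pullback and trace in the usual way.

Let $H$ be a $\Xi$-invariant lift of a power of the Hasse invariant, of weight $k_H$ divisible by $2(p-1)$. For small rational $b > 0$, let $\cU_b^* \subset Y_I^*$ be the affinoid on which $|H| \ge |p|^b$ and the Lagrangian subgroups in the level structure are canonical. Let $\cU_b$ be its good reduction locus. By the theory of the canonical subgroup \cite[\S III.2]{Scho}, the operator $U_p = \prod_v U_v^{e(v/p)}$ takes sections over $\cU_b$ to sections over $\cU_{pb}$. Each $U_v$ preserves the ordinary part of $\cU_b$, so it acts in the limit $b \to 0$.

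Let $\cW$ be the ring of functions on a small closed disc about 0, with coordinate $s$. We shall shrink this disc finitely many times. Put
\[ \cD(Z) = \varinjlim_{b \to 0} \cV^2(\cU_b, Z) \htimes \cW. \]
Following Coleman, we let a Hecke correspondence $(\mathrm{pr}_1, \mathrm{pr}_2)$ act on this space with the extra factor $(\mathrm{pr}_2^* H/\mathrm{pr}_1^* H)^s$. The ratio is congruent to 1 modulo $p^{1/2}$ for small $b$, uniformly for the correspondences prime to $p$, so this is well defined. For an integer $j \ge 0$ in the disc, multiplication by $H^j$ identifies the fibre at $s = j$ with $\varinjlim \cV^k(\cU_b, Z)$, where $k = 2 + j k_H$. Thus $\cD(Z)$ is a module over $\bP = \cW \otimes P[U_v : v \mid p]$.

By the proof of Lemma \ref{lem:morita}, we have
\begin{equation}\label{eq:moritaoc}
\cD(E)[1/\fD] = P[1/\fD] \otimes_{P^\Omega} \varinjlim_b H^0(\cU_b^*, \omega^2) \htimes \cW.
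\end{equation}
Indeed, Lemma \ref{lem:finite} identifies $\cV^2(\cU_b, E)^\Omega$ with the Banach ultrapower of $H^0(\cU_b^*, \omega^2)$. The restriction maps are compact, so the ultrapowers have the same direct limit as the spaces themselves.

Let $\mathfrak{e} = \prod_{i \ne j} (\alpha_i - q_{w_0}^{s k_H} \alpha_j) \in \bP$, where the $\alpha_i$ are the roots of $\chi_{w_0}$. The boundary values of a form of weight $k$ transform under the $\GL_1$ factor of the Klingen Levi subgroup by $|\cdot|^{k-2}$ times characters of finite order, and these characters are trivial at $w_0$. So $\mathfrak{e}$ sends $H^0(\cU_b^*, \omega^2) \htimes \cW$ into its cuspidal subspace. Put $\theta = \fD\mathfrak{e}$; it does not vanish at the point $(s = 0, x_A)$.

A sequence $\Psi = (\Psi_N)$ of classical forms $\Psi_N \in H^0(\cY_{I,1}(N), \omega^k)$ defines a form
\[ \widetilde\Psi = \Big(\sum_{\delta \in \Delta_N} \delta\Psi_N \otimes \delta^{-1}\Big)_N \]
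with coefficients in any Artinian quotient of $\hL$. We call linear combinations of these \emph{liftable}.

\begin{lemma}\label{lem:lift}
For large $k$, every cusp form $\Phi$ of weight $k$ on $Y_I$ is the reduction of a liftable form with coefficients in any given non-zero Artinian quotient of $\hL$. Moreover, the functor $Z \mapsto \cD(Z)[1/\theta]$ is exact.
\end{lemma}

\begin{proof}
The cusp forms of weight $k$ are the sections of the Grauert--Riemenschneider sheaf of $Y_I^*$ twisted by $\omega^{k-3}$. On $\cY_I$, and thus on all its \'etale covers, the canonical sheaf agrees with $\omega^3$ up to a fixed power of $p$. So by Theorem \ref{thm:traces} there is an $a$, independent of $N$, such that $p^a\Phi$ is the trace of some $\Psi_N \in H^0(\cY_{I,1}(N), \omega^k)$. After replacing $\Psi_N$ by $\sum_{w \in \Omega} [w]\Psi_N$, we have $\sum_\delta \delta\Psi_N = p^a\Phi$. This proves the first statement.

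By \eqref{eq:moritaoc}, the module $\cD(E)[1/\theta]$ is generated over $\bP[1/\theta]$ by cuspidal elements of $H^0(\cU_b^*, \omega^2) \htimes \cW$. Each of these is a sum of terms $\phi\,\Phi/H^j$, where $\phi$ is a function and $\Phi$ is a classical cusp form. Such terms lift, by the first statement (we average over $\Xi$ afterwards). So our left exact functor preserves surjections onto $E$. By induction on length, it is exact.
\end{proof}

\begin{proposition}\label{prop:N}
After shrinking the disc, there is a functorial Hecke-stable direct summand $\cN(Z)$ of $\cD(Z)[1/\theta]$ with the following properties.
\begin{enumerate}[(i)]
\item It is finite free over $\cW$, and the $U_v$ act invertibly on it. Each fibre $\cN_j(T)$ is free over $T$, with reduction $\cN_j(E)$.
\item The fibre $\cN_0(E)$ contains the $x_A$-stabilizations of all forms of Iwahori level in $\pi$.
\item For all large integers $j$ in the disc, $\cN_j(T)$ consists of liftable forms.
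\end{enumerate}
\end{proposition}

\begin{proof}
The operator $U_p$ is compact on $H^0(\cU_b^*, \omega^2) \htimes \cW$. Choose a bound exceeding its slopes on $\pi$. After shrinking, Riesz theory \cite{Col} gives a polynomial $\mathfrak{f}$ with unit constant term and a decomposition of this module into a finite free summand $\cN^1$ killed by $\mathfrak{f}(U_p)$, which is the part of slope at most this bound, and a summand on which $\mathfrak{f}(U_p)$ is invertible.

This decomposition passes to the limit over $b$, and to $\cD(E)[1/\theta]$ by \eqref{eq:moritaoc}. By Lemma \ref{lem:lift} it passes to every $\cD(Z)[1/\theta]$, with $\mathfrak{f}$ replaced by a power. The image of $\bP$ in the endomorphisms of $P \otimes_{P^\Omega} \cN^1$ is finite over $\cW$. After shrinking, it is a product of factors indexed by its points above $s = 0$, and $\theta$ is a unit in the factors belonging to $x_A$. Idempotents lift through nilpotent ideals, so these factors cut out a summand $\cN(Z)$ for every $Z$. The functor $\cN$ is exact, which gives (i); and (ii) is clear.

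The affinoid $\cU_b^*$ is a union of components of a Weierstrass domain in the affine variety $Y_I^*[1/H]$. So the quotients $\Phi/H^j$, for $\Phi$ a classical cusp form, are dense in its cuspidal sections. As $\theta$ is invertible on $\cN(E)$, this module is generated over $\bP$ by the projections of finitely many elements $\Phi_i/H^{j_0}$. At $s = j \ge j_0$, these elements become the classical cusp forms $H^{j - j_0}\Phi_i$.

Let $\cC$ be the $T$-module of liftable forms of weight $k = 2 + jk_H$ with coefficients in $T$. It is Hecke-stable. By the argument of Lemma \ref{lem:morita} and d\'evissage, $\cC[1/\theta]$ is finite-dimensional and embeds in the fibre of $\cD(T)[1/\theta]$. So it is preserved by the projector onto $\cN_j(T)$. It surjects onto $\cN_j(E)$ by Lemma \ref{lem:lift}, and hence onto $\cN_j(T)$ by Nakayama's lemma. Finally, $\cC[1/\theta]$ is identified with the subspace of $\cC$ killed by a suitable polynomial in $\theta$ with non-zero constant term. This proves (iii).
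\end{proof}

\subsection{Galois representations in the family}

Let $\bT$ be the subalgebra of $\End_{\cW} \cN(T)$ generated by $\bP$ and the Hecke sequences. It is finite over $\cW$, and it embeds in $\prod_{j \gg 0} \End \cN_j(T)$. After shrinking and discarding some direct factors, we may suppose that at each of its points above $s = 0$ the Hecke sequences have the same eigenvalues as on $\pi$.

For large $j$, let $\bT_j$ be the algebra of endomorphisms of $\cN_j(T)$ generated by $\bT$ and the coefficients of the $\chi_v$ for $v \mid p$. Let $\TT_{j,N}$ be the corresponding $\cO$-algebra of endomorphisms of $H^0(\cY_{I,1}(N), \omega^k)$, where the operators at $p$ are scaled by a power of $p$ independent of $N$. By Proposition \ref{prop:N}(iii), $\prod_N \TT_{j,N}$ acts on $\cN_j(T)$, and its image is an order $\bT_j^\circ \subset \bT_j$. The image of a sequence modulo $p^m$ is determined by its effect on finitely many forms modulo a fixed power of $p$. So, for each $m$, this map is the ultraproduct of surjections
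\begin{equation}\label{eq:surj}
\TT_{j,N} \to \bT_j^\circ/p^m,
\end{equation}
defined for almost all $N$.

\begin{proposition}\label{prop:bigrho}
After shrinking, there is a continuous representation $\boldsymbol\rho: \Gamma \to \GL_4(\bT)$ with Frobenius polynomials $\chi_w$, which satisfies $\boldsymbol\rho \cong \boldsymbol\rho^\vee \otimes \varepsilon^{-1-2sk_H}$ and the relation \eqref{eq:atQ} with $q_v$ replaced by $1$. For $j$ large and $v \mid p$, its specialization $\boldsymbol\rho_j$ over $\bT_j$ is semistable at $v$ with non-negative weights, and $\DD_{\cris}(\boldsymbol\rho_j)^{\varphi_v = U_v}$ is free of rank one.
\end{proposition}

Here and below, we take the component of $\DD_{\cris}$ at one embedding into $E$ of the maximal unramified subfield of $F_v$.

\begin{proof}
The traces of the representations in \S\ref{sect:largeweight} define pseudocharacters with values in the $\TT_{j,N}$. Given $x = (x_N) \in \prod_N G_{F, \Sigma \cup Q_N}$, choose places $w_N$ whose Frobenius elements have the same traces as $x_N$ in $\TT_{j,N}/p^N$, for all relevant $j \le N$. The Hecke operators at the $w_N$ form a Hecke sequence, whose image in $\bT$ we denote by $\tr(x)$.

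This function is a pseudocharacter satisfying the stated identities, since that can be checked at all large $j$. It reduces to $\tr \rho_A$ at each point above $s = 0$. So after shrinking it is the trace of a representation $\boldsymbol\rho$ whose image spans $M_4(\bT)$, and whose matrix entries are linear combinations of finitely many translates of $\tr$ \cite{Rou}.

As $\theta$ and $U_p$ are invertible on $\cN(T)$, this module embeds in $\cV^2(\cU_b, T) \htimes \cW$ for a fixed $b$; it is closed there, being finitely generated. The Hecke sequences have bounded norm on this space. So, after shrinking once more, $\boldsymbol\rho$ takes values in a compact set. Each $\boldsymbol\rho_j$ extends continuously to $\Gamma$, by \eqref{eq:surj}. By compactness, so does $\boldsymbol\rho$.

Let $\cL$ be the lattice $\bT_j^\circ[\boldsymbol\rho_j(\Gamma)] \subset M_4(\bT_j)$. Let $\cL_N$ be the quotient of the group algebra $\TT_{j,N}[G_{F, \Sigma \cup Q_N}]$ by the kernel of the trace pairing. The trace pairing on $\cL$ is non-degenerate. So \eqref{eq:surj}, applied with a larger $m$, gives surjections $\cL_N \to \cL/p^m$ for almost all $N$, which commute with $G_v$ and with the Hecke operators.

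Each $\cL_N$ is a lattice in a sum of constituents of classical representations of weight $k$, so it is semistable and satisfies $\chi_v(\varphi_v) = 0$. By Lemma \ref{lem:liu}, the same holds for $\cL$, and hence for $\boldsymbol\rho_j$. The slope of $U_v$ is bounded independently of $j$, whereas the other roots of $\chi_v$ have slopes tending to infinity with $k$, by weak admissibility. So for large $j$ the $U_v$-eigenspace of $\varphi_v$ is a free direct summand of $\DD_{\st}(\boldsymbol\rho_j)$ of rank one, and it is killed by the monodromy operator.
\end{proof}

\subsection{Crystalline periods in weight 2}

Fix $v \mid p$. For $\alpha \in E^\times$, let $e_\alpha$ be the multiplicity of $\alpha$ as an eigenvalue of $\varphi_v$ on $\DD_{\cris}(\rho_A)$. By Proposition \ref{prop:A}(ii) and the compatibility of the Tate modules of $A$ (see \cite{CI} and \cite[\S 2.8]{BCGP}), we have $L(s - \frac12, \pi_v) = \prod_\alpha (1 - \alpha q_v^{-s})^{-e_\alpha}$.

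\begin{lemma}\label{lem:minpoly}
The minimal polynomial of $U_v$ on $\pi_v^{I_v}$ is divisible by $\prod_\alpha (X - \alpha)^{e_\alpha}$.
\end{lemma}

\begin{proof}
Put $z = \diag(\varpi_v, \varpi_v, 1, 1)$. The normalized Whittaker function $\phi$ of the newvector satisfies
\[ \sum_{i \ge 0} q_v^{2i} \phi(z^i) X^i = \prod_\alpha (1 - \alpha X)^{-e_\alpha} \]
by \cite[Lemma 4.1.1, Theorem 7.5.4]{RS}. The germ at infinity of the sequence $\phi(z^i)$ depends only on the image of the newvector in the Jacquet module for the Siegel parabolic. That module is generated by its Iwahori-fixed vectors, which form a copy of $\pi_v^{I_v}$ on which the central element $q_v^2 z$ acts as $U_v$. So the minimal polynomial of $U_v$ gives a recurrence for the coefficients of the series for large $i$, and the lemma follows.
\end{proof}

Applying a suitable Hecke correspondence at $p$ to $\Phi_T$ and projecting, we obtain an element $\Phi' \in \cN_0(T)$ whose reduction is a vector in $\pi$ on which each $U_v$ has its full minimal polynomial. The ring $P$ and the Hecke sequences act on $\Phi'$ through $T$. So $\tr \boldsymbol\rho$ gives a continuous deformation $\rho_T$ of $\rho_A$ over $T$, inducing the given map $P \to T$. It is self-dual with multiplier $\varepsilon^{-1}$, and it is symplectic because $\rho_A$ is.

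\begin{proposition}\label{prop:periods}
For each $\alpha$, the generalized $\alpha$-eigenspace of $\DD_{\cris}(\rho_T)$ is free of rank $e_\alpha$ over $T$.
\end{proposition}

\begin{proof}
Let $V$ be a representation of $G_v$ over an affinoid algebra $B$, and $u \in B^\times$. Let $\cK(V, u)$ be the second cohomology group of the $(\varphi, \Gamma_v)$-module of $V^\vee(1)$, twisted by the unramified module of rank one on which $\varphi_v = u$. By \cite[\S 4.4]{KPX}, it is finitely generated and commutes with base change. If $B$ is Artinian, local duality gives
\[ \Hom_B(\cK(V, u), Z) = \DD^+(V \otimes_B Z)^{\varphi_v = u} \]
for finite $B$-modules $Z$, where $\DD^+ = (\DD_{\rig})^{\Gamma_v} \subseteq \DD_{\cris}$. This inclusion is an equality for de Rham representations with non-negative weights \cite{Ber}.

By Proposition \ref{prop:bigrho}, $\cK(\boldsymbol\rho_j, U_v)$ surjects onto $\bT_j$ for large $j$, so its zeroth Fitting ideal vanishes. Hence the zeroth Fitting ideal of $\cK(\boldsymbol\rho, U_v)$ is zero in $\bT$.

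Put $e = e_\alpha$, and let $\cK$ be the completion of $\cK(\rho_T, u)$ at $u = \alpha$, a module over $T[[u - \alpha]]$. Its reduction modulo the maximal ideal of $T$ has dimension $e$. So $\cK$ is a quotient of $T^e$, and $u$ acts through some matrix $\Theta \in M_e(T)$. Let $\xi \in T^e$ be a relation. The Fitting ideal of $\cK$ contains the entries of $\operatorname{adj}(u - \Theta)\xi$. These are polynomials in $u$ of degree at most $e - 1$, whose coefficients of $u^{e-1}$ are the entries of $\xi$.

By the previous paragraph, these polynomials, evaluated at $U_v$, kill the generalized $\alpha$-component $\Phi'_\alpha$ of $\Phi'$. But $\Phi'_\alpha, U_v\Phi'_\alpha, \dots, U_v^{e-1}\Phi'_\alpha$ are linearly independent over $T$, by Lemma \ref{lem:minpoly} and the freeness of $\cN_0(T)$. So $\xi = 0$, and $\cK$ is free of rank $e$. By duality, the generalized $\alpha$-eigenspace of $\DD^+(\rho_T)$ is free of rank $e$. By d\'evissage, that of $\DD_{\cris}(\rho_T)$ can be no larger.
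\end{proof}

\begin{corollary}\label{cor:dR}
The representation $V = \rho_T|_{G_v}$ is de Rham.
\end{corollary}

\begin{proof}
Since $V$ is a successive extension of copies of $\rho_A$, the Hodge filtration on $\DD_{\cris}(V)$ has no negative jumps. So its unit root part is admissible, and defines an unramified subrepresentation $V_0$, which is free over $T$ of some rank $e_0$. This is an isotropic direct summand of the $T$-module $V$.

The semistable module of $\rho_A$ has $e_0$ slopes equal to 0, and hence $e_0$ equal to 1. Its part of slope less than 1 is killed by monodromy. By Proposition \ref{prop:periods}, the part of $\DD_{\cris}(V)$ of slope less than 1 is therefore free of rank $4 - e_0$. It lies in $\DD_{\cris}(V_0^\perp)$, since $V/V_0^\perp = V_0^\vee(-1)$ has slope 1. Thus $V_0^\perp$ is crystalline, and by duality so is $V/V_0$.

The class of $V$ in $H^1(F_v, V_0 \otimes V_0^\perp(1) \otimes B_{\dR}^+)$ therefore comes from $H^1(F_v, V_0 \otimes V_0(1) \otimes B_{\dR}^+)$, by \cite[Lemma 3.8.1]{BK}. The latter group is zero, because $V_0$ is unramified.
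\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lgc}]
By Corollary \ref{cor:dR}, the representations $\rho_T$ define a homomorphism of $P$-algebras $R_A \to \widehat{T}$. It is surjective, because the $\delta_{ij}$ generate $\widehat{T}$ topologically. The target has dimension at least $2r - d$ (Proposition \ref{prop:stalks}), while the source is a quotient of a power series ring in $2r - d$ variables (Proposition \ref{prop:tangent}). So the map is an isomorphism.
\end{proof}

\section{Vanishing of Selmer groups}\label{sect:main}

\subsection{Abelian varieties with real multiplication}

\begin{theorem}\label{thm:main}
Under Assumption \ref{ass:main}, we have $H^1_f(F, \Hom(\rho_2, \rho_1) \otimes E) = 0$.
\end{theorem}

\begin{proof}
Suppose not, and carry out the constructions above. By Propositions \ref{prop:A}(iii) and \ref{prop:family}, the completion of $\rho$ at $t = p$ is a de Rham deformation of $\rho_A$. By Theorem \ref{thm:lgc}, the map $P \to E[[t - p]]$ therefore factors through $\widehat{T}$. So $\cM \otimes_{\cA} E[[t-p]]$ is free of rank one.

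The $R[1/p]$-module $\cM \otimes_{\cA} R$ is finitely generated (Proposition \ref{prop:coherent}), so it has positive rank. Hence the image of $\operatorname{Spec} R[1/p]$ lies in an irreducible component $\mathcal{Z}$ of the support of $\cM$. This component contains both $x_0$ and $x_A$.

In particular $\widehat{\cM}_{x_0} \ne 0$. By Proposition \ref{prop:stalks} it is free over $\hL$, so it is Cohen--Macaulay of dimension $2r$. Thus $\dim \mathcal{Z} = 2r$. But the support of $\cM$ has dimension $2r - d$ at $x_A$, by Theorem \ref{thm:lgc}. This is a contradiction.
\end{proof}

\begin{corollary}\label{cor:ell}
Let $E_1, E_2$ be elliptic curves over a totally real field $F$, without complex multiplication and not geometrically isogenous, and let $p$ be any prime. Then every extension of $V_p E_2$ by $V_p E_1$ which is unramified almost everywhere and de Rham above $p$ is split.
\end{corollary}

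\begin{proof}
Assumption \ref{ass:main} holds by the theorems of Serre and Faltings. By purity, the class of such an extension lies in $H^1_f$.
\end{proof}

\subsection{Modular forms}

Let $f, g$ be newforms of weight 2, of any levels and characters. Let $\fp$ be any prime of a number field containing their coefficients. As in \cite[\S 6.3]{LLZ}, let $V(f)$ and $V(g)$ be the associated cohomological $\fp$-adic representations, and put $V = V(f) \otimes V(g)$.

\begin{theorem}\label{thm:newforms}
Suppose that neither $f$ nor $g$ is of CM type, and that $f$ is not a twist of $g$. Then $H^1_f(F', V(1)) = 0$ for every totally real or CM field $F'$.
\end{theorem}

\begin{proof}
The characters of $f$ and $g$ are even, so they become trivial over a totally real field $F$. We choose $F$ to contain the maximal totally real subfield of $F'$.

Let $B$ be a simple factor over $F$ of the abelian variety attached to $f$, whose Tate module contains $V(f)^*$. Let $D$ be its endomorphism algebra, of dimension $e^2$ over its centre $L_f$. The representation $V(f)$ and its conjugates remain absolutely irreducible over $F$. By Faltings' theorem, $L_f$ is generated by traces of Frobenius, which are totally real, and $H_1(B(\mathbb{C}), \QQ)$ has dimension $2e$ over $L_f$. The subspace fixed by complex conjugation is a $D$-module of dimension $e$ over $L_f$, so $e = 1$. Thus $B$ has real multiplication by $L_f$.

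Do the same for $g$, and extend scalars to the compositum $L$ of the two fields. We obtain $B_1$, $B_2$ and $\lambda$ such that $\rho_1$ and $\rho_2$ are models of $V(f)$ and $V(g)$ over $F$. Then $V(1)$ is a scalar extension of $\Hom(\rho_2, \rho_1)$.

The Zariski closure of the image of each $\rho_i$ contains $\SL_2$, since the forms are not CM. If that of $\rho_1 \times \rho_2$ did not contain $\SL_2 \times \SL_2$, Goursat's lemma would show that the two adjoint representations agree on an open subgroup. They would then differ on $G_{\QQ}$ by a character whose square and cube are both trivial, and $f$ would be a twist of $g$. So Assumption \ref{ass:main} holds.

The extension $FF'/F$ has degree at most 2. Applying Theorem \ref{thm:main} to $(B_1, B_2)$, and to $B_1$ and the corresponding quadratic twist of $B_2$, gives $H^1_f(FF', V(1)) = 0$. The result follows since restriction is injective.
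\end{proof}

\begin{corollary}\label{cor:BK}
Under the hypotheses of Theorem \ref{thm:newforms}, let $T_V \subset V$ be any stable lattice.
\begin{enumerate}[(i)]
\item The Bloch--Kato Selmer group $H^1_f(\QQ, (V/T_V)(1))$ is finite. In particular, so is the strict Selmer group $\mathcal{S}_{\{p\}}(\QQ, (V/T_V)(1))$ of \cite[Theorem 7.4.2]{LLZ}.
\item We have $\dim H^1_f(\QQ, V^*) = 1 = \operatorname{ord}_{s=1} L(f, g, s)$.
\item For every $m \ge 1$, the module $H^2_{\mathrm{Iw}}(\QQ(\mu_{mp^\infty}), T_V^*)$ is torsion over the Iwasawa algebra.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (i) is immediate. For (ii), both $V^*$ and $V(1)$ have no invariants, so the Euler characteristic formula gives
\[ \dim H^1_f(\QQ, V^*) - \dim H^1_f(\QQ, V(1)) = \dim \DD_{\dR}(V^*)/\mathrm{Fil}^0 - \dim (V^*)^{+} = 3 - 2. \]
The order of vanishing is computed in \cite[\S 4.4]{LLZ}.

For (iii), apply the theorem to $f$ and $g \otimes \chi$, for $\chi$ of conductor dividing $mp^\infty$. By Poitou--Tate duality, the global $H^2$ of $(V \otimes \chi)^*$ injects into a finite sum of local groups, dual to $H^0(\QQ_\ell, V(1) \otimes \chi)$. These vanish for all but finitely many $\chi$. So $H^2_{\mathrm{Iw}}$ has a finite specialization on each component of the Iwasawa algebra.
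\end{proof}

\subsection{An example}

Let $f$ be the newform of level 11, and $g$ the newform of level 26 and quadratic character considered in \cite[\S 7.6]{LLZ}. The ten hypotheses are verified there at the primes above 17, which gives finiteness at those primes provided that a 17-adic $L$-value is non-zero. Corollary \ref{cor:BK} gives finiteness unconditionally, at every prime of $\QQ(i)$, including those above 2, 5, 11 and 13. It applies equally to the newform of level 11 and either newform of level 37, a pair which is excluded in \emph{op.cit.}\ for every $p$ because both characters are trivial.

\appendix

\section{Ancillary results}

\subsection{Cohomology of large open subsets}

\begin{lemma}\label{lem:finite}
Let $X$ be a normal equidimensional flat $\cO$-scheme, projective over a finitely generated $\cO$-algebra $B$. Let $U \subseteq X$ be an open subset with smooth generic fibre, whose complement has codimension at least 4, and let $\cL$ be a line bundle on $U$. Then $H^0(U, \cL/p)$ is finitely generated over $B$. For $i \le 2$, there is a map from $H^i(U, \cL)$ to a finitely generated $B$-module whose kernel and cokernel are killed by a power of $p$.
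\end{lemma}

\begin{proof}
The associated points of $\cL/p$ have codimension one, so the first statement is Grothendieck's finiteness theorem for open immersions.

Let $\mathbf{D}$ be the dualizing complex of $X$, shifted to begin in degree 0. Extend $\cL^{-1} \otimes \mathcal{H}^0(\mathbf{D})$ to a coherent sheaf $\mathcal{E}$ on $X$, and put $\mathbf{K} = R\mathcal{H}om(\mathcal{E}, \mathbf{D})$. The complex $\mathbf{D}$ has an injective resolution whose $j$-th term is a sum over the points of codimension $j$. So the cohomology of $\mathbf{K}$ with supports in $X - U$ vanishes in degrees less than 4. Hence $H^i(U, \mathbf{K}) = H^i(X, \mathbf{K})$ is finitely generated for $i \le 2$. The natural map $\cL \to \mathbf{K}|_U$ is an isomorphism on the generic fibre, so its cone is killed by a power of $p$.
\end{proof}

We apply this to $\cY \subset \cY^*$, to $\cY_I \subset \cY_I^*$, and to a model of the locus $|H| \ge |p|^{a/a'}$. For the last, take the normalized flat closure of the subscheme $uH^{a'} = p^a$ in the total space of $\omega^{-a'k_H}$ over $\cY_I^*$. It is projective over the affine cone, its boundary has codimension at least $2d - 1$, and for small $a/a'$ it is preserved by the correspondences prime to $p$. Its $p$-adic completion has $\cU_b^*$, for $b = a/a'$, as a union of components of its generic fibre.

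\subsection{Traces from finite covers}

\begin{theorem}[Bhatt--Ma--Patakfalvi--Schwede--Tucker--Waldron--Witaszek]\label{thm:traces}
Let $X$ be a normal integral scheme, flat and projective over $\cO$, with canonical sheaf $K_X$ and an ample line bundle $\cL$. Let $\mathcal{J}$ be the Grauert--Riemenschneider sheaf of its generic fibre. For $j \gg 0$, every section of $\mathcal{J} \otimes \cL^j$ has a non-zero multiple which lies in the image of the trace map
\[ H^0(X', K_{X'} \otimes \cL^j) \to H^0(X, K_X \otimes \cL^j) \]
simultaneously for all finite surjective maps $X' \to X$ with $X'$ normal and integral.
\end{theorem}

\begin{proof}
By \cite[Theorem B]{BMP}, the test module $\tau(K_X)$ has generic fibre $\mathcal{J}$, and a sufficiently ample twist of it is generated by sections which are traces from every finite cover. Such sections form a module over $\bigoplus_j H^0(X, \cL^j)$. By Serre's theorem, they therefore span $H^0(\mathcal{J} \otimes \cL^j)$ for $j \gg 0$.
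\end{proof}

\subsection{Limits of semistable representations}

\begin{lemma}\label{lem:liu}
Let $\cL$ be a lattice in a $p$-adic representation of $G_v$, where $v \mid p$, with commuting endomorphisms $t_1, \dots, t_l$. Fix an integer $h$ and a polynomial $\psi$ over $\ZZ_p$ in $l + 1$ variables. Suppose that for each $m$ there is a surjection $\cL_m \to \cL/p^m$, equivariant for $G_v$ and for endomorphisms $t_i$ of $\cL_m$, where $\cL_m$ is a lattice in a semistable representation with weights in $[0, h]$, and $\psi(\varphi_v, t_1, \dots, t_l) = 0$ on $\DD_{\st}(\cL_m)$. Then $\cL$ is semistable with weights in $[0, h]$, and the same relation holds on $\DD_{\st}(\cL)$.
\end{lemma}

\begin{proof}
Semistability is the main theorem of \cite{Liu}. Let $\mathfrak{M}(-)$ denote the Breuil--Kisin module, so that $\mathfrak{M}/u\mathfrak{M}$ is a $\varphi$-stable lattice in $\DD_{\st}$. If $\cL_m'$ is the kernel of the given surjection, then $\mathfrak{M}(\cL_m)/\mathfrak{M}(\cL_m')$ and $\mathfrak{M}(\cL)/p^m$ are torsion Breuil--Kisin modules of height at most $h$ with the same Galois realization.

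By \cite[Theorem 2.4.2]{Liu}, there is a constant $a$, depending only on $F_v$ and $h$, and there are maps between these modules in both directions which realize multiplication by $p^a$. They commute with the $t_i$, since the realization functor is faithful. Reducing modulo $u$, we see that $p^{2a}\psi(\varphi_v, t_1, \dots, t_l)$ kills $\mathfrak{M}(\cL)/(u, p^m)$. Now let $m \to \infty$.
\end{proof}

\end{document}
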